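\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\f}{\frac}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\bB}{\bar B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\eqdefa}{\overset{\rm def}{=}}

\newtheorem{Def}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
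\newtheorem{col}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Global large solutions of MHD boundary layer equations]
{Global large solutions and finite time breakdown for MHD boundary layer equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a strong tangential magnetic field prevents singularities in the two-dimensional MHD boundary layer equations. When the two Reynolds numbers coincide, a smooth solution is global as soon as the background field exceeds a universal multiple of the supremum norm of the initial perturbation and of the time integral of the pressure gradient. No derivative of the data has to be small, and neither analyticity nor monotonicity is assumed. For any ratio of the Reynolds numbers, we obtain global solutions under a scale invariant condition, which every smooth compactly supported perturbation satisfies once the field is strong enough. A non-vanishing field is not sufficient by itself: for equal Reynolds numbers and a uniform initial field, finite time breakdown occurs at every Alfv\'en Mach number greater than one.
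\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

This paper deals with large smooth solutions of the two-dimensional MHD boundary layer equations, posed for $(x,y)\in\R^2_+\eqdefa\R\times]0,\infty[$:
\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\p_tu+u\p_xu+v\p_yu-\p_y^2u+\p_xp=b\p_xb+h\p_yb,\\
\p_tb+u\p_xb+v\p_yb-\ka\p_y^2b=b\p_xu+h\p_yu,\\
\p_xu+\p_yv=0,\quad \p_xb+\p_yh=0,\\
(u,v,\p_yb,h)|_{y=0}=0,\quad \lim_{y\to+\infty}(u,b)=(U,B),\\
(u,b)|_{t=0}=(u_0,b_0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $(u,v)$ and the magnetic field $(b,h)$, and $\ka>0$ is the ratio of the Reynolds number to the magnetic Reynolds number. The outer flow $(U,B,p)(t,x)$ is given and obeys Bernoulli's law
\begin{equation}\label{Bern}
\p_tU+U\p_xU+\p_xp=B\p_xB,\qquad \p_tB+U\p_xB=B\p_xU.
\end{equation}

The system \eqref{MHD} describes a conducting fluid near a no-slip, perfectly conducting wall; see \cite{GP,LXY1,LXY2} for its derivation and justification. For $b=h=0$ it is the Prandtl system. The latter is locally well-posed for monotone data \cite{Ol,AWXY,MW} and for analytic or Gevrey data \cite{SC,DG}, but is in general ill-posed in Sobolev spaces \cite{GD}. Its small analytic solutions were shown to be almost global in \cite{IV} and global in \cite{PZ}. Its large solutions can blow up in finite time \cite{EE,KVW}, which is the mathematical form of unsteady separation.
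\smallskip

A magnetic field along the wall is expected to stabilize the layer. Liu, Xie and Yang \cite{LXY1} confirmed this for short times: \eqref{MHD} is locally well-posed in Sobolev spaces whenever $b_0$ has a positive lower bound. Without this condition, local solutions exist in the Gevrey class $3/2$ \cite{LY}. For perturbations of size $\e$, lifespans of order almost $\e^{-2}$ were obtained by Xie and Yang \cite{XY} in the analytic class, and by Chen, Ren, Wang and Zhang \cite{CRWZ} in Sobolev spaces. Liu and Zhang \cite{LZ}, whose paper is our starting point, constructed global solutions for small analytic data, with a non-zero background field allowed if $\ka=1$. Extensions were given in \cite{LX,TW}. The closest result to ours is due to Li, Xu and Yang \cite{LXuY}. For $\ka=1$ and a Dirichlet condition on $b$, they proved global existence for perturbations of a uniform field which have zero vertical mean and are small, with eight tangential derivatives, in a Gaussian weighted space.

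In these global results the data are small in norms that contain tangential derivatives, and the proofs rest on the time decay produced by the vertical diffusion, as for the Prandtl system. They leave open the basic question about magnetic stabilization: \emph{can the field prevent the singularities which large solutions of the Prandtl system develop?} We show that it does if the flow is slow enough compared with the Alfv\'en speed, and that it need not if the flow is faster than this speed.
\smallskip

Following \cite[Section 5]{LXY1}, we take the magnetic stream function $\psi\eqdefa\int_0^yb\,dy'$ as the vertical coordinate. Integrating the second equation of \eqref{MHD} over $[0,y]$ gives
\begin{equation}\label{psi}
\p_t\psi+u\p_x\psi+v\p_y\psi=\ka\p_y^2\psi,\qquad\hbox{while}\qquad b\p_x\psi+h\p_y\psi=0.
\end{equation}
If $\inf b>0$, then in the variables $(t,x,\eta)$, $\eta=\psi(t,x,y)$, the operators $\p_y$, $b\p_x+h\p_y$ and $\p_t+u\p_x+v\p_y$ become $b\p_\eta$, $b\p_x$ and $\p_t+u\p_x+\ka bb_\eta\p_\eta$ respectively. Hence \eqref{MHD} turns into
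\begin{equation}\label{mag}
\left\{\begin{array}{l}
u_t+uu_x-bb_x+p_x=b^2u_{\eta\eta}+(1-\ka)bb_\eta u_\eta,\\
b_t+ub_x-bu_x=\ka b^2b_{\eta\eta},\\
u|_{\eta=0}=b_\eta|_{\eta=0}=0.
\end{array}\right.
\end{equation}
Conversely, a solution of \eqref{mag} with $\inf b>0$ satisfies $(1/b)_t+(u/b)_x=-\ka b_{\eta\eta}$, and one returns to \eqref{MHD} by setting $y=\int_0^\eta b^{-1}d\eta'$, $v=y_t+uy_x+\ka b_\eta$ and $h=by_x$.

We write $C_b^\infty$ for the space of smooth functions that are bounded together with each of their derivatives. We always assume that $U,B,\p_xp\in C^\infty_b([0,T]\times\R)$ for every $T<\infty$.

\begin{Def}\label{def1}
A smooth solution of \eqref{MHD} is \emph{regular} on $[0,T]$ if $(1+y)^n\p^\alpha_{t,x,y}(u-U,b-B)$ is bounded on $[0,T]\times\R^2_+$ for all $n$ and $\alpha$. It is \emph{non-degenerate} if moreover $\inf b>0$. On an interval $[0,T[$, these properties are required on each compact subinterval.

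The data $(u_0,b_0)$ are \emph{admissible} if $(1+y)^n\p^\alpha_{x,y}(u_0-U|_{t=0},b_0-B|_{t=0})$ is bounded for all $n$ and $\alpha$, if $\inf b_0>0$, and if the time derivatives of all orders at $t=0$, computed from the equations \eqref{mag}, satisfy the boundary conditions in \eqref{mag}.
\end{Def}

The last requirement is the usual compatibility condition. It holds, for instance, if $\p_xp=0$, $u_0=0$ near the wall and $b_0$ is constant near the wall. No decay in $x$ is imposed, so periodic data are included. Since the derivatives of the change of variables and of its inverse grow at most linearly, the rapid decay in Definition \ref{def1} has the same meaning in $y$ and in $\eta$.

Our main result is the following.

\begin{thm}\label{thm1}
There is an absolute constant $\de_1>0$ with the following property. Let $\ka=1$, let $(u_0,b_0)$ be admissible, and suppose that for some constant $\bB>0$
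\begin{equation}\label{hyp1}
\bigl\||u_0|+|b_0-\bB|\bigr\|_{L^\infty}+\int_0^\infty\|\p_xp(t)\|_{L^\infty}\,dt\leq\de_1\bB.
\end{equation}
Then \eqref{MHD} has a unique regular solution on $[0,\infty[$, and $|u|+|b-\bB|\leq\de_1\bB$ everywhere.
\end{thm}

\begin{rmk}
(1) The condition \eqref{hyp1} does not restrict any derivative of the data. The vorticity, the current and the compression rate $-\p_xu_0$ may be arbitrarily large, and the flow may reverse any number of times. No such statement can hold for the Prandtl system. Indeed the scaling $u\mapsto\lam u(t,x/\lam,y)$ makes the data of \cite{EE} as small in $L^\infty$ as one wishes.

(2) The outer flow need not decay in time. Uniform streams and Alfv\'en wave trains $U=U_0(x+\bB t)$, $B=\bB+U$, have $\p_xp=0$. For the far fields of size $\e$ considered in \cite{LZ}, the integral in \eqref{hyp1} is $O(\e)$.
\end{rmk}

For general $\ka$ we consider perturbations of finite energy. In the variables $(x,y)$, let
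\[
\fe(t)\eqdefa\|(u,b-\bB)(t)\|_{L^2},\qquad
\ff(t)\eqdefa\|(b\p_x+h\p_y)(u,b)(t)\|_{L^2}+\|\p_y^2(u,b)(t)\|_{L^2}.
\]

\begin{thm}\label{thm2}
For each $\ka>0$ there are $\e_\ka,C_\ka>0$ with the following property. Let $(U,B,\p_xp)=(0,\bB,0)$ with $\bB>0$. Let $(u_0,b_0)$ be admissible, with $\fe(0)$ and $\ff(0)$ finite, and suppose that
\begin{equation}\label{hyp2}
|u_0|+|b_0-\bB|\leq\bB/4\andf \fe(0)\,\ff(0)^3\leq\e_\ka\bB^6.
\end{equation}
Then \eqref{MHD} has a unique regular solution on $[0,\infty[$. It is non-degenerate, and
\begin{equation}\label{concl2}
\fe(t)\leq\fe(0),\qquad\ff(t)\leq C_\ka\ff(0),\qquad\lim_{t\to\infty}\|(u,b-\bB)(t)\|_{L^\infty}=0.
\end{equation}
If $\ka=1$, one may replace \eqref{hyp2} by \eqref{hyp1}.
\end{thm}

If $(u_0,b_0-\bB)$ is a fixed element of $C_c^\infty(\R^2_+)$, then $\fe(0)\ff(0)^3=O(\bB^3)$ as $\bB\to\infty$. Therefore, \emph{for every $\ka>0$, every such perturbation, however large, generates a global smooth solution once the field is strong enough}.

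The next result shows that some condition on the strength of the field is needed.

\begin{thm}\label{thm3}
Let $\ka=1$, $(U,B,\p_xp)=(0,\bB,0)$ and $b_0\equiv\bB>0$. For every $\fa>1$ and $T>0$ there is $u_0\in C_c^\infty(\R^2_+)$, odd in $x$ and with $\|u_0\|_{L^\infty}=\fa\bB$, such that \eqref{MHD} has no regular solution on $[0,T]$, degenerate or not, with $u$ odd and $b$ even in $x$. In particular, the non-degenerate regular solution with these data has lifespan at most $T$.
\end{thm}

\begin{rmk}
(1) Let $\ka=1$, $b_0\equiv\bB$ and $u_0\in C_c^\infty(\R_+^2)$. The number $\fa=\|u_0\|_{L^\infty}/\bB$ is the Alfv\'en Mach number of the data. By Theorems \ref{thm1} and \ref{thm3}, the threshold $\fa_*$ below which all such data yield global non-degenerate solutions satisfies $0<\de_1\leq\fa_*\leq1$. For every $\fa<1$, Lemma \ref{lemmax} gives $b\geq(1-\fa)\bB$ as long as the solution is regular. We do not know whether $\fa_*=1$.

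(2) The proof of global existence uses no time decay. The left-hand side of \eqref{mag} is the Chaplygin gas system with density $1/b$. It is linearly degenerate, and it concentrates mass when two fast streams collide \cite{Br}; this is the mechanism behind Theorem \ref{thm3}. The main new point is a modified energy for $\p_x(u,b)$ and $\p_\eta^2(u,b)$, whose estimate closes under a bound on the amplitude alone. Its correctors are in the spirit of Bernstein's method, of hypocoercivity \cite{Vi}, and of the interaction functionals of \cite{BB}. The use of the transversality of the two families of Alfv\'en waves goes back to \cite{BSS}; see \cite{JRZ} for recent work on the full MHD system in a strong field.
\end{rmk}

We close this section with some notation. We set $w\eqdefa(u,b-1)$, regarded as a function of $(t,x,\eta)$, and write the equations in \eqref{mag} as
\begin{equation}\label{vec}
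w_t+Aw_x=V+f\with V=F_\eta+N,\quad F=Dw_\eta,\quad f=(-p_x,0),
\end{equation}
where
\[
A=u\,{\rm Id}-bJ,\quad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad D=b^2\begin{pmatrix}1&0\\0&\ka\end{pmatrix},\quad N=-bb_\eta\bigl((1+\ka)u_\eta,\,2\ka b_\eta\bigr).
\]
Thus $V_2=\ka b^2b_{\eta\eta}$, and $F_2$ vanishes on the wall. For a vector $Y=(Y_1,Y_2)$ we put $Y^\pm\eqdefa Y_2\pm Y_1$. The Els\"asser variables are $z^\pm\eqdefa w^\pm=b-1\pm u$. Integrals without a domain are over $\R^2_+$, and $\langle s\rangle=(1+s^2)^{1/2}$. Unless stated otherwise, the constants $c$, $C$ and those implied in $\lesssim$ and $O(\cdot)$ depend only on $\ka$.

\section{Outline of the argument and proof of Theorems \ref{thm1} and \ref{thm2}}\label{sect2}

The equations \eqref{MHD} and \eqref{Bern} are invariant under
\[
(u,b)\mapsto\lam(u,b)(t,x/\lam,y),\qquad (U,B,\p_xp)\mapsto\lam(U,B,\p_xp)(t,x/\lam),
\]
and so are the three theorems, if $\bB$ is replaced by $\lam\bB$. From now on we take $\bB=1$.

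The local theory in weighted Sobolev spaces is due to \cite{LXY1}. We need a version without decay or periodicity in $x$, together with a continuation criterion. It is proved in Section \ref{sect6}.

\begin{prop}\label{proploc}
For admissible data, \eqref{MHD} has a non-degenerate regular solution on a maximal interval $[0,T^*[$. Any regular solution with the same data coincides with it as long as both exist. If $T^*<\infty$, then $b^{-1}+|w|+|\nabla_{t,x,\eta}w|$ is unbounded on $[0,T^*[\times\R^2_+$.
\end{prop}

By a \emph{weight} we mean a function
\[
\om(x,\eta)=\exp\bigl(-\langle x-x_0\rangle-\langle\eta-\eta_0\rangle\bigr)\with x_0\in\R,\ \eta_0\geq0.
\]
Uniformly in $(x_0,\eta_0)$, we have $|\p^\alpha\om|\leq C_\alpha\om$, the integral of $\om$ is comparable to $1$, and the values of $\om$ on any unit square are comparable to each other. We put $\|a\|_\om^2\eqdefa\int|a|^2\om$ and
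\[
\cE\eqdefa1+\|w_x\|_\om^2+\|w_{\eta\eta}\|_\om^2,\qquad
\cD\eqdefa\|w_{x\eta}\|_\om^2+\|w_{\eta\eta\eta}\|_\om^2.
\]
The following estimate is the heart of the paper. It is proved in Section \ref{sect4}.

\begin{prop}\label{propkey}
For each $\ka>0$ there is $\de_\ka\in]0,1/4]$ with the following property. If $w\in C_b^\infty([0,T]\times\R^2_+)$ solves \eqref{mag} and $|u|+|b-1|\leq\de_\ka$, then for every weight and every $t\leq T$,
\begin{equation}\label{key}
\cE(t)+\int_0^t\cD\,dt'\leq\Lam e^{\Lam t}\cE(0),
\end{equation}
where $\Lam$ depends only on $\ka$ and on a bound for $\|p_x\|_{W^{1,\infty}([0,T]\times\R)}$.
\end{prop}

Note that \eqref{key} is linear in $\cE(0)$, which may be of any size. In Section \ref{sect5} we show that $\cE$ controls the regularity of the solution.

\begin{prop}\label{prophigh}
Let $T<\infty$, and let $w$ solve \eqref{mag} and belong to $C_b^\infty([0,T']\times\R^2_+)$ for all $T'<T$. Suppose that $|w|\leq1/4$, and that $\cE(t)$ is bounded uniformly with respect to $t<T$ and to the weight. Then $\nabla_{t,x,\eta}w$ is bounded on $[0,T[\times\R^2_+$.
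\end{prop}

Combining the three propositions, we obtain a criterion valid for all $\ka$ and all outer flows.

\begin{col}\label{col}
If the solution of Proposition \ref{proploc} satisfies $|u|+|b-1|\leq\de_\ka$ on $[0,T^*[\times\R^2_+$, then $T^*=\infty$.
\end{col}

For $\ka=1$ the amplitude obeys a maximum principle, although the wall couples the two Els\"asser variables. We prove it at the end of this section.

\begin{lem}\label{lemmax}
Let $\ka=1$ and $\varpi(t)\eqdefa\int_0^t\|\p_xp\|_{L^\infty}dt'$. Every regular solution of \eqref{MHD} satisfies
\[
\inf(b_0-|u_0|)-\varpi(t)\leq (b\pm u)(t,x,y)\leq\sup(b_0+|u_0|)+\varpi(t).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\de_1$ be the constant of Proposition \ref{propkey} for $\ka=1$. Since $|u|+|b-1|=\max_\pm|b\pm u-1|$, Lemma \ref{lemmax} and \eqref{hyp1} give $|u|+|b-1|\leq\de_1$ for $t<T^*$. Hence $T^*=\infty$ by Corollary \ref{col}.
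\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Multiply the first two equations of \eqref{MHD} by $ue^{-\sigma\langle x\rangle}$ and $(b-1)e^{-\sigma\langle x\rangle}$, add and integrate. The transport terms form a divergence. Its flux is tangent to the wall, and its horizontal component is bounded by a multiple of $u^2+(b-1)^2$. We apply Gronwall's lemma and let $\sigma\to0$ to obtain, for $t<T^*$,
\begin{equation}\label{L2}
\fe(t)^2+2\int_0^t\bigl(\|\p_yu\|_{L^2}^2+\ka\|\p_yb\|_{L^2}^2\bigr)dt'\leq\fe(0)^2.
\end{equation}

Suppose that $|u|+|b-1|\leq\de_\ka$ on $[0,t]$. As $p_x=0$, the function $w(\lam^2t,\lam^2x,\lam\eta)$ also solves \eqref{mag}, with the same bound. We apply \eqref{key} to it at time $t/\lam^2$, with $x_0=\eta_0=0$. Changing variables and dividing by $\lam$, we get, with $\om_\lam\eqdefa\om(x/\lam^2,\eta/\lam)$,
\begin{multline*}
\int|(w_x,w_{\eta\eta})(t)|^2\om_\lam+\int_0^t\!\!\int|(w_{x\eta},w_{\eta\eta\eta})|^2\om_\lam\\
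\leq\Lam e^{\Lam t/\lam^2}\Bigl(\lam^{-1}+\int|(w_x,w_{\eta\eta})(0)|^2\om_\lam\Bigr).
\end{multline*}
Here $\Lam$ depends only on $\ka$. Letting $\lam\to\infty$ yields
\begin{equation}\label{unif}
\|(w_x,w_{\eta\eta})(t)\|_{L^2}^2+\int_0^t\|(w_{x\eta},w_{\eta\eta\eta})\|_{L^2}^2dt'\lesssim\|(w_x,w_{\eta\eta})(0)\|_{L^2}^2.
\end{equation}

Whenever $|w|\leq1/4$, the quantity $\fe$ is comparable to $\|w\|_{L^2}$, and $\ff$ is comparable to $\|(w_x,w_{\eta\eta})\|_{L^2}$. This follows from $d\eta=b\,dy$, from $\p_y^2=b^2\p_\eta^2+bb_\eta\p_\eta$, and from the first inequality of \eqref{half} below, used in both variables. By \eqref{Agmon} we then have $\|w\|_{L^\infty}^4\lesssim\fe\,\ff^3$. Consequently, if $\e_\ka$ is small enough, $|u|+|b-1|\leq\de_\ka/2$ at $t=0$. By \eqref{L2} and \eqref{unif}, the same bound holds on any interval $[0,t]$ on which $|u|+|b-1|\leq\de_\ka$. By continuity it holds on $[0,T^*[$, and Corollary \ref{col} gives $T^*=\infty$. If $\ka=1$ and \eqref{hyp1} holds, we use Theorem \ref{thm1} instead of this continuity argument.

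In both cases \eqref{L2} and \eqref{unif} hold for all $t$, which gives the first two assertions of \eqref{concl2}. The inequality
\[
\|w\|_{L^\infty}^4\lesssim\|w\|_{L^2}\|w_x\|_{L^2}\|w_\eta\|_{L^2}\|w_{x\eta}\|_{L^2}
\]
shows that $\int_0^\infty\|w\|_{L^\infty}^4dt<\infty$. Moreover $w_t$ is bounded in $L^2$ by \eqref{mag}, so that $t\mapsto w(t)$ is uniformly continuous in $L^\infty$ by \eqref{Agmon}. Thus $\|w(t)\|_{L^\infty}\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmax}]
We work in the variables $(x,y)$ on a compact time interval. Adding and subtracting the first two equations of \eqref{MHD}, we find
\begin{equation}\label{Els}
\cL_\pm(b\pm u)=\mp\p_xp\with \cL_\pm\eqdefa\p_t+(u\mp b)\p_x+(v\mp h)\p_y-\p_y^2.
\end{equation}
Let $\varrho\eqdefa1+x^2+(y-1)^2$. Since $u,b$ are bounded and $v,h$ grow at most linearly in $y$, we have $\cL_\pm(e^{\lam t}\varrho)>0$ for $\lam$ large. For $\sigma>0$ put
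\[
\Theta^\pm\eqdefa b\pm u-\sup(b_0+|u_0|)-\varpi(t)-\sigma e^{\lam t}\varrho.
\]
These functions are negative at $t=0$ and for large $|(x,y)|$, and $\cL_\pm\Theta^\pm<0$. Suppose that one of them vanishes at some point, and consider the first time at which this happens. The point cannot be interior, so it lies on the wall. There $\Theta^+=\Theta^-$, so both functions attain their maximum at this point, and $\p_y\Theta^\pm\leq0$. But on the wall
\[
\p_y(\Theta^++\Theta^-)=2\p_yb+4\sigma e^{\lam t}=4\sigma e^{\lam t}>0.
\]
Hence $\Theta^\pm<0$ everywhere, and $\sigma\to0$ gives the upper bound. The lower bound follows in the same way from $-(b\pm u)$.
\end{proof}

\section{Preliminaries and technical lemmas}\label{sect3}

We first recall the Gagliardo--Nirenberg inequalities \cite{Ni} in the form we need. Let $I$ be an interval of length between $1/2$ and $2$, let $\phi$ be a smooth function on $I$ with values in a Hilbert space, and put $[\phi]_m\eqdefa\|\phi\|_{L^\infty(I)}+\|\phi^{(m)}\|_{L^2(I)}$. Then
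\begin{gather}
\|\phi^{(j)}\|_{L^{2m/j}(I)}\leq C_m\|\phi\|_{L^\infty(I)}^{1-j/m}[\phi]_m^{j/m}\qquad(0\leq j\leq m),\label{GN1}\\
\|\phi'\|_{L^\infty(I)}\lesssim\|\phi\|_{L^\infty(I)}^{3/5}[\phi]_3^{2/5},\qquad
\|\phi''\|_{L^\infty(I)}\lesssim\|\phi\|_{L^\infty(I)}^{1/5}[\phi]_3^{4/5}.\label{GN2}
\end{gather}
Indeed, for $j<m$ and $r\leq1/4$, Taylor's formula bounds $r^j|\phi^{(j)}(s)|$ by a multiple of $\|\phi\|_{L^\infty}+r^{m-1}\int_{I\cap[s-r,s+r]}|\phi^{(m)}|$. One estimates the integral by the maximal function for \eqref{GN1}, and by the Cauchy--Schwarz inequality for \eqref{GN2}, and then optimizes in $r$. On the half-line we have the scale invariant inequalities
\begin{equation}\label{half}
\begin{gathered}
\|\phi'\|_{L^4}^2\lesssim\|\phi\|_{L^\infty}\|\phi''\|_{L^2},\\
|\phi(0)|\lesssim\|\phi\|_{L^2}^{3/4}\|\phi''\|_{L^2}^{1/4},\qquad
|\phi'(0)|\lesssim\|\phi\|_{L^2}^{1/4}\|\phi''\|_{L^2}^{3/4}.
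\end{gathered}
\end{equation}
On a unit square $S=I\times I'$, the trace theorem \cite[Chapter 1, Theorem 3.1]{LM} gives
\begin{equation}\label{trace}
\sup_{x\in I}\|a(x,\cdot)\|_{H^1(I')}\lesssim\|(a,a_x,a_{\eta\eta})\|_{L^2(S)}.
\end{equation}
In particular the right-hand side controls $\|a\|_{L^\infty(S)}$. Applying this to $a(\lam^2x,\lam\eta)$ and optimizing in $\lam$, we get on $\R^2_+$
\begin{equation}\label{Agmon}
\|a\|_{L^\infty}\lesssim\|a\|_{L^2}^{1/4}\|(a_x,a_{\eta\eta})\|_{L^2}^{3/4}.
\end{equation}

In the rest of this section and in Section \ref{sect4}, $w\in C_b^\infty([0,T]\times\R_+^2)$ solves \eqref{mag} with
\[
|u|+|b-1|\leq\de\leq1/4,
\]
and $\om$ is any weight. The letter $\Lam$ denotes constants that may depend on $\ka$, $\de$ and $\|p_x\|_{W^{1,\infty}}$. We stress that $c$, $C$, $\lesssim$ and $O(\cdot)$ do not depend on $\de$ or $p$. We define the self-interaction and cross-interaction terms
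\[
\cN_s\eqdefa\sum_\pm\|z_x^\pm z_\eta^\pm\|_\om^2,\qquad
\cN_c\eqdefa\sum_\pm\|z_x^\pm z_\eta^\mp\|_\om^2,\qquad
\cN\eqdefa\cN_s+\cN_c=4\bigl\||w_x||w_\eta|\bigr\|_\om^2.
\]

\begin{Def}\label{defR}
The symbol $\cR$ stands for any quantity such that
\[
|\cR|\leq C\de^{1/4}(\cD+\cN)+\Lam\cE.
\]
\end{Def}

To keep track of the nonlinear terms we use the pointwise majorants
\begin{gather*}
G\eqdefa1+|p_x|+|w_x|+|w_{\eta\eta}|+|w_\eta|^2,\qquad H\eqdefa|w_\eta||w_{\eta\eta}|+|w_\eta|^3,\\
K\eqdefa(1+|w_\eta|)G+|w_{x\eta}|+|w_{\eta\eta\eta}|.
\end{gather*}
Observe that $|w_\eta|\leq G\leq K$ and $|w_x||w_\eta|+H\leq K$. The formulas following \eqref{vec} give
\begin{equation}\label{point}
\begin{gathered}
|F|\lesssim|w_\eta|,\qquad|N|\lesssim|w_\eta|^2,\qquad|F_x|\lesssim K,\qquad|N_x|\lesssim|w_\eta|K,\\
V=Dw_{\eta\eta}+O(|w_\eta|^2),\qquad V_\eta=Dw_{\eta\eta\eta}+O(H).
\end{gathered}
\end{equation}

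\begin{lem}\label{lemrem}
We have
\begin{gather}
\bigl\||w_\eta|^2\bigr\|_\om\lesssim\de\cE^{1/2},\qquad\|H\|_\om\lesssim\de(1+\cD)^{1/2},\label{r1}\\
\|G\|_\om^2\leq\Lam\cE,\qquad c(\cE+\cD)\leq\|K\|_\om^2\leq C(\cD+\cN)+\Lam\cE,\label{r2}\\
\int\bigl(\de^{1/4}K^2+HK+\Lam GK\bigr)\om=\cR,\label{r3}\\
\int_{\eta=0}(1+|w_\eta|)G^2\om\,dx=\cR.\label{r4}
\end{gather}
\end{lem}

\begin{proof}
Fix $x$ and a unit interval in $\eta$. On this interval, \eqref{GN1} gives $\|w_\eta\|_{L^4}^2\lesssim\de[w]_2$ and
\[
\|H\|_{L^2}\leq\|w_\eta\|_{L^6}\|w_{\eta\eta}\|_{L^3}+\|w_\eta\|_{L^6}^3\lesssim\de[w]_3.
\]
We square, multiply by the weight, sum over the intervals and integrate in $x$. This proves \eqref{r1}. Then \eqref{r2} follows from the definitions of $G$ and $K$, and \eqref{r3} follows from \eqref{r1}, \eqref{r2} and Young's inequality.

On the wall we have $u_t=u_x=b_\eta=0$, and the first equation of \eqref{mag} reduces to
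\[
bb_x=p_x-b^2u_{\eta\eta}.
\]
Hence $G\leq\Lam+C(|w_{\eta\eta}|+|w_\eta|^2)$ there. Let $d(x)$ be the quantity $[w(x,\cdot)]_3$ for the interval $[0,1]$. By \eqref{GN2} and Young's inequality, at $\eta=0$,
\[
(1+|w_\eta|)G^2\leq\bigl(1+C\de^{3/5}d^{2/5}\bigr)\bigl(\Lam+C\de^{2/5}d^{8/5}\bigr)\leq C\de d^2+\Lam.
\]
Since $\int_\R d(x)^2\om(x,0)\,dx\lesssim1+\cD$, this proves \eqref{r4}.
\end{proof}

A direct estimate of the first integral in the next lemma would only give the bound $\|K\|^2_\om$. The gain of a power of $\de$ is essential in what follows.

\begin{lem}\label{lemcubic}
Let $a_1,a_2\in\{z^+,z^-\}$. Then
\begin{equation}\label{cubic}
\int\p_xa_1\,\p_\eta a_2\,V^\pm_\eta\,\om=\cR\andf\int\p_\eta a_1\,\p_\eta a_2\,(V^\pm_x+f_x^\pm)\,\om=\cR.
\end{equation}
\end{lem}

\begin{proof}
In the second integral, we integrate the term containing $V_x^\pm$ by parts in $x$. As $|V||w_\eta|\lesssim H$, the integrand is then bounded by $(CHK+\Lam G^2)\om$, and \eqref{r3} applies.

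We turn to the first integral. By \eqref{point}, $V_\eta={\rm diag}(1,\ka)w_{\eta\eta\eta}+O(\de K+H)$. In view of \eqref{r3}, it suffices to treat $\int\p_xa_1\,\p_\eta a_2\,\p_\eta^3a_3\,\om$, where $a_3$ is a component of $w$. Set
\[
\phi\eqdefa a_1\,\p_\eta a_2\sqrt\om\andf\chi\eqdefa\p_\eta a_3\sqrt\om.
\]
Then
\begin{gather*}
\phi_x=\bigl(\p_xa_1\p_\eta a_2+O(\de K)\bigr)\sqrt\om,\qquad\phi_{\eta\eta}=O\bigl(H+|w_\eta|^2+\de K\bigr)\sqrt\om,\\
\chi_x=O(K)\sqrt\om,\qquad\chi_{\eta\eta}=\bigl(\p_\eta^3a_3+O(G)\bigr)\sqrt\om.
\end{gather*}
So our integral equals $\int\phi_x\chi_{\eta\eta}+\cR$. Moreover, by \eqref{r1} and \eqref{r2},
\begin{equation}\label{phichi}
\|(\phi_x,\chi_x,\chi_{\eta\eta})\|_{L^2}\lesssim\|K\|_\om\andf\|\phi_{\eta\eta}\|_{L^2}\lesssim\de\|K\|_\om.
\end{equation}
We take the Fourier transform in $x$ and integrate by parts twice in $\eta$:
\[
\Bigl|\int\phi_x\chi_{\eta\eta}\Bigr|\lesssim\|\phi_{\eta\eta}\|_{L^2}\|\chi_x\|_{L^2}+\int_\R|\xi|\bigl(|\hat\phi||\hat\chi_\eta|+|\hat\phi_\eta||\hat\chi|\bigr)(\xi,0)\,d\xi.
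\]
By \eqref{half} and H\"older's inequality in $\xi$, the last integral is at most a multiple of
\[
\|\phi_x\|_{L^2}^{\f34}\|\phi_{\eta\eta}\|_{L^2}^{\f14}\|\chi_x\|_{L^2}^{\f14}\|\chi_{\eta\eta}\|_{L^2}^{\f34}
+\|\phi_x\|_{L^2}^{\f14}\|\phi_{\eta\eta}\|_{L^2}^{\f34}\|\chi_x\|_{L^2}^{\f34}\|\chi_{\eta\eta}\|_{L^2}^{\f14}.
\]
Hence \eqref{phichi} gives $|\int\phi_x\chi_{\eta\eta}|\lesssim\de^{1/4}\|K\|_\om^2$, and we conclude by \eqref{r3}.
\end{proof}

\section{Modified energy estimate of $(w_x,w_{\eta\eta})$}\label{sect4}

In this section we prove Proposition \ref{propkey}. There are three steps. An energy estimate controls $\cD$ in terms of $\cN$. A first corrector controls $\cN_s$ up to a remainder. A second corrector controls $\cN_c$ in terms of $\cN_s$.

For the first step we differentiate along the flow and along the magnetic field. The operators
\[
Z_0\eqdefa\p_t+u\p_x\andf Z_1\eqdefa b\p_x
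\]
are tangent to the wall, and \eqref{vec} gives
\begin{equation}\label{Z}
Z_0w=JZ_1w+V+f,\qquad[Z_0,Z_1]=(Z_0b-Z_1u)\p_x=V_2\p_x.
\end{equation}
Since $(1/b)_t+(u/b)_x=-b^{-2}V_2$, any vector-valued function $g$ satisfies
\begin{equation}\label{sym}
\p_t\Bigl(\f{|g|^2}{2b}\Bigr)+\p_x\Bigl(\f{u|g|^2}{2b}-\f{Jg\cdot g}2\Bigr)=\f gb\cdot(Z_0g-JZ_1g)-\f{V_2|g|^2}{2b^2}.
\end{equation}

\begin{lem}\label{lemE0}
Let $E_0\eqdefa\int(2b)^{-1}\bigl(|Z_0w|^2+|Z_1w|^2\bigr)\om$. There are $c_1,C_1>0$, depending only on $\ka$, such that
\begin{equation}\label{E0}
\f d{dt}E_0+c_1\cD\leq C_1\cN+\cR.
\end{equation}
\end{lem}

\begin{proof}
Let $i\in\{0,1\}$ and $g=Z_iw$. By \eqref{Z} and \eqref{point} we have $|g|\lesssim G$, $|g_\eta|\lesssim K$ and
\[
Z_0g-JZ_1g=Z_i(V+f)+V_2J^{1-i}w_x.
\]
We multiply \eqref{sym} by $\om$ and integrate. The flux is $O(G^2)$ and $|Z_if|\leq\Lam$, so
\begin{equation}\label{E0a}
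\f d{dt}\int\f{|g|^2}{2b}\om=\int\f gb\cdot Z_iV\,\om+\int V_2\,q\,\om+\cR\with q\eqdefa\f gb\cdot J^{1-i}w_x-\f{|g|^2}{2b^2}.
\end{equation}
Put $\mathcal I\eqdefa\int|w_\eta|GK\om$. We have $|q|\lesssim G^2$ and $|q_\eta|\lesssim GK$. As $V_2=\p_\eta F_2+N_2$ and $F_2$ vanishes on the wall, an integration by parts gives $\int V_2q\om=O(\mathcal I)$.

Next, $[\p_\eta,Z_i]$ equals $u_\eta\p_x$ or $b_\eta\p_x$. Therefore $Z_iw_\eta=g_\eta+O(|w_\eta|G)$, and
\[
Z_iF=Dg_\eta+O(|w_\eta|G),\qquad Z_iV=\p_\eta Z_iF+O(|w_\eta|K).
\]
On the wall $g\cdot Z_iF=0$, because $Z_iu=0$ and $Z_iF_2=0$ there. Integrating by parts, we obtain
\[
\int\f gb\cdot Z_iV\,\om=-\int b^{-1}Dg_\eta\cdot g_\eta\,\om+O(\mathcal I)+\cR,
\]
where $\cR$ accounts for the derivative of the weight. Since $|w_\eta|G\leq|w_x||w_\eta|+H+\Lam G$, \eqref{r3} gives $\mathcal I\leq\cN^{1/2}\|K\|_\om+\cR$. Summing \eqref{E0a} over $i$, we arrive at
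\begin{equation}\label{E0b}
\f d{dt}E_0+c\sum_{i=0,1}\|\p_\eta Z_iw\|_\om^2\leq C\cN^{1/2}\|K\|_\om+\cR.
\end{equation}
Finally, $f$ does not depend on $\eta$, so that
\[
bw_{x\eta}=\p_\eta Z_1w-b_\eta w_x\andf Dw_{\eta\eta\eta}=\p_\eta Z_0w-J\p_\eta Z_1w+O(H).
\]
Thus $\cD\leq C\sum_i\|\p_\eta Z_iw\|_\om^2+C\cN+\cR$. We insert this in \eqref{E0b} and use \eqref{r2} and Young's inequality to get \eqref{E0}.
\end{proof}

The term $\cN$ cannot be absorbed by interpolation, since there is no diffusion in $x$. We control it through the equations of the Els\"asser variables. Let
\[
s_\pm\eqdefa u\mp b=\mp(1+z^\mp),\qquad L_\pm\eqdefa\p_t+s_\pm\p_x,\qquad L_\pm'a\eqdefa\p_ta+\p_x(s_\pm a).
\]
From \eqref{vec} we find
\begin{gather}
L_\pm z^\pm=V^\pm+f^\pm,\qquad L_\pm b=V_2+b\,\p_xs_\pm,\label{z1}\\
L'_\pm z_x^\pm=V_x^\pm+f_x^\pm,\qquad L_\pm z_\eta^\pm=\pm z_x^\pm z_\eta^\mp+V_\eta^\pm.\label{z2}
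\end{gather}
Combining the second identity of \eqref{z1} with the first of \eqref{z2}, we see that the terms containing $\p_xs_\pm$ cancel in
\begin{equation}\label{z3}
L_\pm'\bigl(b(z_x^\pm)^2\bigr)=V_2(z_x^\pm)^2+2bz_x^\pm(V_x^\pm+f_x^\pm).
\end{equation}
Since $L'_\pm(a_1a_2)=a_2L_\pm'a_1+a_1L_\pm a_2$, we also have the rule
\begin{equation}\label{rule}
\f d{dt}\int a_1a_2\,\om=\int\bigl(a_2L'_\pm a_1+a_1L_\pm a_2\bigr)\om+\cR\qquad\hbox{if}\quad|a_1a_2|\lesssim G^2.
\end{equation}

\begin{lem}\label{lemE1}
Let $E_1\eqdefa I_1+\f{\ka-1}2I_2$, where
\[
I_1\eqdefa\sum_\pm\int b\,(z^\pm)^2(z_x^\pm)^2\om\andf I_2\eqdefa\sum_\pm\pm\int z_x^\pm(z_\eta^\pm)^2\om.
\]
Then
\begin{equation}\label{E1}
\f d{dt}E_1+(1+\ka)\cN_s=\cR.
\end{equation}
\end{lem}

\begin{proof}
We apply \eqref{rule} with $a_1=b(z_x^\pm)^2$ and $a_2=(z^\pm)^2$. The terms containing $f$ are bounded by $\Lam G^2$. So \eqref{z1} and \eqref{z3} give $\f d{dt}I_1=T_1+T_2+T_3+\cR$, with
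\begin{gather*}
T_1=\sum_\pm\int2bz^\pm(z_x^\pm)^2V^\pm\om,\qquad T_2=\sum_\pm\int(z^\pm)^2(z_x^\pm)^2V_2\,\om,\\
T_3=\sum_\pm\int2b(z^\pm)^2z_x^\pm V_x^\pm\om.
\end{gather*}
In each of these we insert $V=F_\eta+N$. By \eqref{point}, the integrands containing $N$ or $N_x$ are $O(\de K^2)\om$ and contribute $\cR$. We integrate the terms containing $F$ by parts in $\eta$.

In $T_1$ and $T_2$ the boundary terms are $\cR$ by \eqref{r4}. Every interior integrand that retains an undifferentiated factor $z^\pm$ is $O(\de K^2)\om$. The only other one is $-2bz_\eta^\pm(z_x^\pm)^2F^\pm\om$, which comes from $T_1$. Since $b=1+O(\de)$ and
\[
2F^\pm=2b^2(\ka b_\eta\pm u_\eta)=b^2\bigl((\ka+1)z_\eta^\pm+(\ka-1)z_\eta^\mp\bigr),
\]
we obtain
\[
T_1+T_2=-(1+\ka)\cN_s-(\ka-1)\cM+\cR\with\cM\eqdefa\sum_\pm\int(z_x^\pm)^2z_\eta^+z_\eta^-\,\om.
\]

In $T_3$ the interior integrands are $-\p_\eta\bigl(2b(z^\pm)^2z_x^\pm\om\bigr)F_x^\pm=O(\de K^2)\om$. The boundary term is
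\[
-\sum_\pm\int_{\eta=0}2b(z^\pm)^2z_x^\pm F_x^\pm\,\om\,dx.
\]
It vanishes, because $z^+=z^-$ and $F^+=-F^-$ along the wall. Thus $T_3=\cR$ and
\begin{equation}\label{I1}
\f d{dt}I_1+(1+\ka)\cN_s+(\ka-1)\cM=\cR.
\end{equation}

For $I_2$ we apply \eqref{rule} with $a_1=z_x^\pm$ and $a_2=(z_\eta^\pm)^2$. By \eqref{z2},
\[
\f d{dt}I_2=2\cM+\sum_\pm\pm\int\Bigl((z_\eta^\pm)^2(V_x^\pm+f_x^\pm)+2z_x^\pm z_\eta^\pm V_\eta^\pm\Bigr)\om+\cR.
\]
Lemma \ref{lemcubic} reduces this to $\f d{dt}I_2=2\cM+\cR$. Together with \eqref{I1}, this proves \eqref{E1}.
\end{proof}

\begin{lem}\label{lemE2}
Let $E_2\eqdefa-\int(z_x^+-z_x^-)z_\eta^+z_\eta^-\,\om$. There is $C_2>0$, depending only on $\ka$, such that
\begin{equation}\label{E2}
\f d{dt}E_2+\cN_c\leq C_2\,\cN_s^{1/2}(\cD+\cN_c)^{1/2}+\cR.
\end{equation}
\end{lem}

\begin{proof}
As $L_\pm=L_\mp\mp2b\p_x$, we deduce from \eqref{z2} that
\[
L_\pm(z_\eta^+z_\eta^-)=\pm z_x^\pm(z_\eta^\mp)^2\mp z_\eta^\pm\bigl(z_x^\mp z_\eta^\pm+2bz_{x\eta}^\mp\bigr)+z_\eta^+V_\eta^-+z_\eta^-V_\eta^+.
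\]
We apply \eqref{rule} with $a_1=\pm z_x^\pm$ and $a_2=z_\eta^+z_\eta^-$, and add the two resulting identities. All the terms containing $V$ or $f$ are covered by Lemma \ref{lemcubic}. We are left with
\[
\f d{dt}E_2+\cN_c=\sum_\pm\int z_x^\pm z_\eta^\pm\bigl(z_x^\mp z_\eta^\pm+2bz_{x\eta}^\mp\bigr)\om+\cR,
\]
and the Cauchy--Schwarz inequality gives \eqref{E2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Let $k_2\eqdefa C_1+c_1$ and $k_1\eqdefa k_2+(k_2C_2)^2/(2c_1)$. These numbers depend only on $\ka$. Put
\[
E\eqdefa E_0+k_1E_1+k_2E_2.
\]
By \eqref{E0}, \eqref{E1}, \eqref{E2} and Young's inequality,
\begin{equation}\label{Etot}
\f d{dt}E+\f{c_1}2(\cD+\cN)\leq C\de^{1/4}(\cD+\cN)+\Lam\cE.
\end{equation}

It remains to compare $E$ with $\cE$. By \eqref{r1},
\[
|E_1|+|E_2|\lesssim\de^2\|w_x\|_\om^2+\|w_x\|_\om\bigl\||w_\eta|^2\bigr\|_\om\lesssim\de\cE.
\]
By \eqref{r2}, $E_0\leq\Lam\cE$. Conversely, we have $bw_x=Z_1w$ and $Dw_{\eta\eta}=Z_0w-JZ_1w-f+O(|w_\eta|^2)$, so that $\cE\leq CE_0+C\de^2\cE+\Lam$.

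We now fix $\de=\de_\ka$, depending only on $\ka$, so small that the terms containing powers of $\de$ in these estimates and in \eqref{Etot} can be absorbed. Then there is a constant $\Lam_0$, of the same kind as $\Lam$, such that
\[
c\,\cE\leq E+\Lam_0\leq\Lam\cE\andf\f d{dt}(E+\Lam_0)+\f{c_1}4\cD\leq\Lam(E+\Lam_0).
\]
Gronwall's lemma yields \eqref{key}.
\end{proof}

\section{Energy estimates of the higher tangential derivatives}\label{sect5}

In this section we prove Proposition \ref{prophigh}, and we work under its assumptions. Constants may now depend on $T$, $p$, the initial data, the bound for $\cE$ and the number of derivatives. They do not depend on $t<T$, on the weight, or on the unit square $S=I\times I'\subset\R^2_+$ under consideration. By \eqref{trace},
\begin{equation}\label{H1}
\sup_{x\in I}\|w(t,x,\cdot)\|_{H^1(I')}\lesssim1.
\end{equation}

\begin{lem}\label{lemhigh}
For every $m\geq1$ we have $\|\p_x^mw(t)\|_{L^2(S)}\lesssim1$.
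\end{lem}

\begin{proof}
\emph{Step 1: the equation of $\bg_m\eqdefa Z_1^mw$.} By a monomial of type $(m,k)$ we mean a smooth function of $b>0$, multiplied by factors $\p_x^j\p_\eta^lw_i$ with $l\in\{0,1\}$, where the $j$'s add up to $m$ and the $l$'s add up to $k$. Thus $\bg_m$ is a sum of monomials of type $(m,0)$. We claim that
\begin{equation}\label{gm}
Z_0\bg_m-JZ_1\bg_m=\p_\eta\bF_m+\bN_m+Z_1^mf,
\end{equation}
where $\bF_m$ and $\bN_m$ are sums of monomials of types $(m,1)$ and $(m,2)$ respectively, and the second component of $\bF_m$ vanishes on the wall. For $m=0$ this is \eqref{Z}, with $\bF_0=F$ and $\bN_0=N$. Applying $Z_1$ to \eqref{gm} and using $[Z_0,Z_1]=\ka b^2b_{\eta\eta}\p_x$, we obtain the claim for $m+1$, with
\begin{gather*}
\bF_{m+1}=Z_1\bF_m+\ka b^2b_\eta\p_x\bg_m,\\
\bN_{m+1}=Z_1\bN_m-b_\eta\p_x\bF_m-\ka b_\eta\p_\eta(b^2\p_x\bg_m).
\end{gather*}

Fix $m\geq1$. Let $\Pi_k$ denote any sum of monomials of type $(m,k)$, and let $\Pi_1'$ denote any $\Pi_1$ in which $\p_x^mw_\eta$ does not occur. The recursion shows that
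\begin{equation}\label{lead}
\bF_m=b^mD\p_x^mw_\eta+\Pi_1'\andf\p_\eta(b^{-1}\bg_m)=b^{m-1}\p_x^mw_\eta+\Pi_1'.
\end{equation}

\emph{Step 2: product estimates.} Put
\[
e_S\eqdefa1+\|\p_x^mw\|_{L^2(S)}\andf d_S\eqdefa e_S+\|\p_x^mw_\eta\|_{L^2(S)}.
\]
We apply \eqref{GN1} in $x$, to functions with values in $L^2(I')$ and in $H^1(I')$. Thanks to \eqref{H1} and to the inequality $\|\phi\|_{L^\infty(I')}^2\lesssim\|\phi\|_{L^2(I')}\|\phi\|_{H^1(I')}$, we get on $S$, for $0\leq j\leq m$,
\[
\|\p_x^jw_\eta\|_{L_x^{2m/j}(L^2_\eta)}\lesssim d_S^{j/m}\andf\|\p_x^jw\|_{L_x^{2m/j}(L^\infty_\eta)}\lesssim(e_Sd_S)^{j/(2m)}.
\]
In each monomial of $\Pi_1'$, at least one $x$ derivative falls on a factor with $l=0$. Hence H\"older's inequality gives, with $\theta=1/(2m)$,
\begin{equation}\label{prod}
\begin{gathered}
\|\Pi_0\|_{L^2_x(L^\infty_\eta)}+\|\Pi_1'\|_{L^2(S)}\lesssim e_S^\theta d_S^{1-\theta},\\
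\|\Pi_1\|_{L^2(S)}+\|\Pi_2\|_{L^2_x(L^1_\eta)}+\|Z_1^mf\|_{L^2(S)}\lesssim d_S.
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{equiv}
e_S\lesssim1+\|\bg_m\|_{L^2(S)}.
\end{equation}
To see this, fix $\eta$ and use on $I$ the variable $s$ given by $ds=dx/b$. Then $Z_1=\p_s$ and $\p_x=b^{-1}\p_s$. So $\p_x^mw$ is a sum of products of $s$ derivatives of $w$ of total order $m$, with bounded coefficients. By \eqref{GN1}, its $L^2$ norm is at most a multiple of $1+\|\p_s^mw\|_{L^2}$. Squaring and integrating in $\eta$ gives \eqref{equiv}.

\emph{Step 3: the energy estimate.} We use \eqref{sym} with $g=\bg_m$, multiply by $\om$ and integrate. On the wall $\bg_m\cdot\bF_m=0$ and $b_\eta=0$, so that
\begin{multline*}
\f d{dt}\int\f{|\bg_m|^2}{2b}\om=-\int\bF_m\cdot\p_\eta\bigl(b^{-1}\bg_m\om\bigr)+\f\ka2\int b_\eta\,\p_\eta\bigl(|\bg_m|^2\om\bigr)\\
+\int b^{-1}\bg_m\cdot\bigl(\bN_m+Z_1^mf\bigr)\om+O\bigl(\|\bg_m\|_\om^2\bigr).
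\end{multline*}
By \eqref{lead}, the first integral contributes
\[
-\int b^{2m-1}D\p_x^mw_\eta\cdot\p_x^mw_\eta\,\om\leq-c\|\p_x^mw_\eta\|_\om^2.
\]
Note that $b_\eta\bg_m$ is of the form $\Pi_1'$. All the other integrands are therefore bounded by $\om$ times sums of products
\[
|\Pi_1'||\Pi_1|\andf|\Pi_0|\bigl(|\Pi_0|+|\Pi_1|+|\Pi_2|+|Z_1^mf|\bigr).
\]
By \eqref{prod}, the integral of such a product over $S$ is at most $Ce_S^\theta d_S^{2-\theta}\leq\sigma d_S^2+C_\sigma e_S^2$, for any $\sigma>0$. We sum, with the weight, over a tiling of $\R^2_+$ by unit squares. Taking $\sigma$ small and using \eqref{equiv}, we find
\[
\f d{dt}\int\f{|\bg_m|^2}{2b}\om\lesssim1+\|\bg_m\|_\om^2.
\]
Gronwall's lemma bounds $\|\bg_m(t)\|_\om$, and \eqref{equiv} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prophigh}]
On unit squares, $w(t)$ is bounded in $L^2_x(H^2_\eta)$ by assumption, and in $H^m_x(L^2_\eta)$ for every $m$ by Lemma \ref{lemhigh}. Since $|w_t|\lesssim G$, \eqref{r2} shows that $w_t$ is bounded in $L^2(S)$. We apply the interpolation inequality
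\[
\|a\|_{H^2_x(H_\eta^{7/4})}\lesssim\|a\|_{L^2}^{1/16}\|a\|_{H_x^{32}(L^2_\eta)}^{1/16}\|a\|_{L^2_x(H^2_\eta)}^{7/8}
\]
to $w(t)$ and to $w(t)-w(t')$. It follows that $w$ is bounded and H\"older continuous in time with values in $H^2_x(H^{7/4}_\eta)$. By the Sobolev embedding, $w$, $w_x$ and $w_\eta$ are bounded, and H\"older continuous in $(t,\eta)$ uniformly in $x$.

For each fixed $x$, the system \eqref{mag} now consists of two scalar equations
\[
u_t-b^2u_{\eta\eta}=r_1,\qquad b_t-\ka b^2b_{\eta\eta}=r_2,
\]
with a homogeneous Dirichlet and a homogeneous Neumann condition. Their coefficients and right-hand sides are bounded in a fixed H\"older space. The local Schauder estimates \cite[Chapter IV, \S10]{LSU} bound $w_t$ for $T/2\leq t<T$. For $t\leq T/2$ it is bounded by assumption.
\end{proof}

\section{Local existence and continuation}\label{sect6}

In this section we prove Proposition \ref{proploc} by a parabolic regularization. Let $w^{[j]}$ be the value of $\p_t^jw$ at $t=0$ computed from \eqref{vec}. Borel's construction
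\[
w^a\eqdefa\sum_{j\geq0}\zeta(t/\sigma_j)\f{t^j}{j!}w^{[j]},
\]
where $\zeta$ is a cut-off function equal to $1$ near $0$ and $\sigma_j\to0$ fast enough, gives a function in $C_b^\infty(\R\times\R^2_+)$ with these time derivatives. It satisfies the boundary conditions, because the data are admissible. For $0\leq\e\leq1$ consider
\begin{equation}\label{reg}
w_t+Aw_x=V+f+\e\p_x^2(w-w^a),\qquad(u,b_\eta)|_{\eta=0}=0,\qquad w|_{t=0}=w^{[0]}.
\end{equation}
For a smooth solution, $\tilde w\eqdefa w-w^a$ vanishes to infinite order at $t=0$. We extend $\tilde w$ by zero, and $w$ by $w^a$, to $t<0$.

\begin{lem}\label{lemloc}
Let $w\in C_b^\infty([0,T]\times\R^2_+)$ solve \eqref{reg}, with $b>0$, $T\leq M$ and
\begin{equation}\label{boot}
b^{-1}+|w|+|\nabla_{t,x,\eta}w|\leq M.
\end{equation}
Then each derivative of $w$ is bounded by a constant that depends only on its order and on $M$, $\ka$, $w^a$ and $p$.
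\end{lem}

\begin{proof}
In this proof the constants have the dependence just stated. For $t\geq0$,
\begin{equation}\label{tw}
\tilde w_t+A\tilde w_x-\p_\eta(D\tilde w_\eta)-\e\tilde w_{xx}=P(t,x,\eta,\tilde w,\tilde w_\eta),
\end{equation}
where $A$ and $D$ are evaluated at $w$, and $P$ is a polynomial in $(\tilde w,\tilde w_\eta)$ with coefficients in $C_b^\infty$. We extend these coefficients smoothly to $t<0$. Let $\p^\alpha$ denote derivatives in $(t,x)$ only, and put
\[
e_m\eqdefa\sum_{|\alpha|\leq m}\|\p^\alpha\tilde w\|_\om^2,\qquad d_m\eqdefa\sum_{|\alpha|\leq m}\|\p^\alpha\tilde w_\eta\|_\om^2,\qquad d_{-1}\eqdefa0.
\]
For fixed $\eta$, on the rectangles $]-1,t[\times I$ with $|I|=1$, we use Moser's inequalities (see \cite[Chapter 2]{Ma}): for $|\alpha|\leq m$,
\begin{gather*}
\|a_1a_2\|_{H^m}\lesssim\|a_1\|_{L^\infty}\|a_2\|_{H^m}+\|a_1\|_{H^m}\|a_2\|_{L^\infty},\\
\|[\p^\alpha,a_1]a_2\|_{L^2}\lesssim\|\nabla a_1\|_{L^\infty}\|a_2\|_{H^{m-1}}+\|a_1\|_{H^m}\|a_2\|_{L^\infty}.
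\end{gather*}
We sum over $I$ and integrate in $\eta$ with the weight. By \eqref{boot}, this gives
\begin{gather*}
\int_0^t\|\p^\alpha P\|_\om^2\,dt'\lesssim1+\int_0^t(e_m+d_m)\,dt',\\
\int_0^t\Bigl(\|[\p^\alpha,A]\tilde w_x\|_\om^2+\|[\p^\alpha,D]\tilde w_\eta\|_\om^2\Bigr)dt'\lesssim1+\int_0^t(e_m+d_{m-1})\,dt'.
\end{gather*}
Now apply $\p^\alpha$ to \eqref{tw}, multiply by $\om\,\p^\alpha\tilde w$ and integrate. The matrix $A$ is symmetric, and $\p^\alpha\tilde w\cdot\p^\alpha(D\tilde w_\eta)=0$ on the wall since $D$ is diagonal. Young's inequality then gives, uniformly in $\e$,
\[
e_m(t)+\int_0^td_m\,dt'\lesssim1+\int_0^t(e_m+d_{m-1})\,dt'.
\]
By Gronwall's lemma and induction on $m$, the left-hand side is bounded for every $m$, uniformly in the weight. The Sobolev embedding in $(t,x)$ shows that each $\p^\alpha\tilde w(t,x,\cdot)$ is bounded in $H^1$ of unit intervals. Solving \eqref{tw} for $\tilde w_{\eta\eta}$, we see that $\p^\alpha\tilde w_{\eta\eta}$ is bounded in $L^1$ of unit intervals, so that $\p^\alpha\tilde w_\eta$ is bounded. The equation then bounds $\p^\alpha\p_\eta^k\tilde w$ for all $k$, by induction on $k$.
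\end{proof}

\begin{proof}[Proof of Proposition \ref{proploc}]
For $\e>0$, \eqref{reg} is a uniformly parabolic system with diagonal principal part, and its data are compatible to all orders. The Schauder theory of the scalar Dirichlet and Neumann problems \cite[Chapter IV, \S5]{LSU} and the contraction principle give a local solution in $C_b^\infty$. It continues as long as $b^{-1}$, $w$ and all derivatives of $w$ stay bounded. Choose $M$ so that \eqref{boot} holds at $t=0$ with $M-1$ in place of $M$. Lemma \ref{lemloc} bounds all derivatives of $w$ as long as \eqref{boot} holds. Hence the solution exists and satisfies \eqref{boot} on a time interval independent of $\e$. By the Arzel\`a--Ascoli theorem, a subsequence converges as $\e\to0$ to a solution of \eqref{mag} in $C_b^\infty$ with $\inf b>0$.

Let $w'\in C_b^\infty$ be another solution of the equations \eqref{vec}, not necessarily satisfying the boundary conditions. The difference $\bar w=w-w'$ satisfies
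\[
|\bar w_t+A\bar w_x-\p_\eta(D\bar w_\eta)|\leq C'(|\bar w|+|\bar w_\eta|),
\]
where $C'$ depends on both solutions. Consequently, with a larger $C'$,
\begin{equation}\label{diff}
\f d{dt}\|\bar w\|_\om^2\leq C'\|\bar w\|_\om^2+2\int_{\eta=0}|\bar w\cdot D\bar w_\eta|\,\om\,dx.
\end{equation}
If $w'$ satisfies the boundary conditions, the last term vanishes, and we obtain uniqueness. Since $\inf b$ is continuous in time for any regular solution, this proves the uniqueness statement of the proposition.

Next take $w'=(U,B-1)$, which solves \eqref{vec} by \eqref{Bern}. The last term of \eqref{diff} is then at most $C'e^{-\eta_0}$. Hence $\|\bar w(t)\|_\om$ decays faster than any power of $\eta_0$, uniformly in $x_0$, because it does so at $t=0$. Interpolating with the bounds on the derivatives, we find that all derivatives of $\bar w$ decay rapidly. Thus $w$ defines a non-degenerate regular solution of \eqref{MHD}.

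Finally, suppose that $T^*<\infty$ and that \eqref{boot} holds on $[0,T^*[$ for some $M$. By Lemma \ref{lemloc} with $\e=0$, $w$ extends to $C_b^\infty([0,T^*]\times\R^2_+)$, and $w(T^*)$ is admissible. The solution can then be continued beyond $T^*$, which is a contradiction.
\end{proof}

\section{Finite time breakdown above the Alfv\'en speed}\label{sect7}

We let two streams that are faster than the Alfv\'en speed collide at $x=0$. We then construct a non-negative quantity in the region $x>0$ which is initially small, and which must leave this region at a fixed rate if the solution stays regular.

\begin{proof}[Proof of Theorem \ref{thm3}]
We work in the variables $(x,y)$, with $\bB=1$. Let $\beta\eqdefa\fa-1$ and $M\eqdefa\fa+1$. Choose $\e>0$ such that $\e(2M^2+M)T\leq\beta/2$, and put
\[
\ell\eqdefa\f{M+\beta}\e,\qquad R\eqdefa\sqrt\ell+1,\qquad\gamma\eqdefa\int_0^\infty\Bigl(\f\beta2-\e(s-R)^2\Bigr)_+^3ds>0.
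\]
Next choose $\sigma\in]0,\ell[$ such that
\begin{equation}\label{sigma}
2\sigma\sqrt\ell\,(M+\beta)^3<\gamma T.
\end{equation}
Let $u_0\in C_c^\infty(\R^2_+)$ be odd in $x$, with $|u_0|\leq\fa$ and
\[
u_0=-\fa\quad\hbox{on}\quad[\sigma,\ell]\times[1,2R-1].
\]
The data $(u_0,1)$ are admissible. Suppose that there is a regular solution on $[0,T]$ with $u$ odd and $b$ even in $x$.

By Lemma \ref{lemmax}, $|b\pm u|\leq M$, and so $|b|\leq M$. On the axis $x=0$ we have $u=h=0$ by symmetry. There the second equation of \eqref{MHD} reads
\[
\p_tb+v\p_yb-\p_y^2b=(\p_xu)\,b,\qquad\p_yb|_{y=0}=0,\qquad b|_{t=0}=1.
\]
The coefficients are bounded, so the maximum principle gives $b(t,0,y)>0$.

Consider the function
\[
\Theta\eqdefa b+u+\beta-\e\bigl((\psi-R)^2+x+(2M^2+M)t\bigr).
\]
By \eqref{psi} and \eqref{Els}, $\cL_+\psi=\cL_+(b+u)=0$. Hence $\cL_+(\psi-R)^2=-2b^2$, and
\[
\cL_+\Theta=-\e\bigl(-2b^2+(u-b)+2M^2+M\bigr)\leq0.
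\]
By convexity, the $C^2$ function $\Phi\eqdefa(\Theta_+)^3$ also satisfies $\cL_+\Phi\leq0$.

If $x\geq0$ and $\Theta>0$, then $x<\ell$ and $1<\psi<2R-1$. Since $|\psi|\leq My$ and $\psi-y$ is bounded, the restriction of $\Phi$ to $\{x\geq0\}$ is supported in a compact set that does not meet the wall. The vector field $(u-b,v-h)$ is divergence free. Integrating $\cL_+\Phi\leq0$ over $\{x>0\}$, we therefore obtain
\[
\f d{dt}\int_{x>0}\Phi\,dxdy\leq-\int_0^\infty(b\,\Phi)(t,0,y)\,dy.
\]
On the axis, $b+u=b>0$, so that $\Theta\geq\beta/2-\e(\psi-R)^2$ for $t\leq T$. Changing variables by $d\psi=b\,dy$, we see that the right-hand side is at most $-\gamma$. As $\Phi\geq0$, it follows that
\[
\int_{x>0}\Phi|_{t=0}\,dxdy\geq\gamma T.
\]

On the other hand, at $t=0$ we have $\psi=y$, and $b+u+\beta=0$ on $[\sigma,\ell]\times[1,2R-1]$. So in the region $x\geq0$, the function $\Phi|_{t=0}$ is supported in $[0,\sigma]\times[1,2R-1]$, where it is at most $(M+\beta)^3$. This contradicts \eqref{sigma}.

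It remains to prove the last assertion. The problem \eqref{MHD} with these data is invariant under $(u,b)(t,x,y)\mapsto(-u,b)(t,-x,y)$. By uniqueness, the solution of Proposition \ref{proploc} has $u$ odd and $b$ even in $x$. Hence $T^*\leq T$.
\end{proof}

\end{document}
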